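\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\bs}{\bar\sigma}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\loc}{{\rm loc}}
\newcommand{\sgn}{\operatorname{sgn}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The double bubble problem for fractional perimeters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a double bubble theorem for the fractional perimeter of order $s$. In every dimension, for any two volumes and for $s$ close to $1$, the isoperimetric cluster is unique up to isometries, and it is bounded by three disks of revolution spanning a common sphere. For every $s\in(0,1)$ we prove that isoperimetric double bubbles are rotationally symmetric and that their energy is a strictly concave function of the volumes.
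\end{abstract}

\maketitle

\section{Introduction}

This paper is about the clusters which enclose two given volumes with least fractional perimeter. For $n\ge2$ and $s\in(0,1)$, the \emph{fractional perimeter} of a Borel set $E\subset\R^n$ is
\[
P_s(E)=\int_E\int_{E^c}\frac{dx\,dy}{|x-y|^{n+s}}\,.
\]
The study of its minimizers began with \cite{CRS}. As $s\to1^-$, $(1-s)P_s$ converges to $\omega_{n-1}$ times the classical perimeter, where $\omega_{n-1}$ is the volume of the unit ball of $\R^{n-1}$; see \cite{BBM,Dav,ADPM}.

An \emph{$N$-cluster} $\E$ consists of disjoint chambers $\E(1),\dots,\E(N)$ of finite volume. We write $\E(0)$ for the complement of their union, $m(\E)\in\R^N$ for the vector of their volumes, and
\begin{equation}\label{problem}
P_s(\E)=\frac12\sum_{h=0}^NP_s(\E(h))\,,\qquad \gamma_s(m)=\inf\big\{P_s(\E):m(\E)=m\big\}\,.
\end{equation}
Minimizers are called \emph{isoperimetric clusters}. Colombo and Maggi \cite{CM} proved that they exist for every $m\in(0,\infty)^N$, that they are bounded, and that their boundary $\pa\E$ is a $C^{1,\alpha}$-hypersurface outside a closed set of dimension at most $n-2$. They posed the problem of characterizing these clusters in the basic cases. For $N=1$ they are balls \cite{FS}. For $N=2$, to our knowledge, neither uniqueness, nor symmetry, nor the connectedness of the chambers has been established for any $s$. Our main result solves this case when $s$ is close to $1$.

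\begin{theorem}\label{thm main}
For every $n\ge2$ and $M\ge1$ there is $s_0=s_0(n,M)<1$ with the following property. If $s\in(s_0,1)$ and $M^{-1}\le m_1/m_2\le M$, then the isoperimetric $2$-cluster $\E$ with volumes $(m_1,m_2)$ is unique up to isometries. Moreover:
\begin{enumerate}
\item[(i)] $\E$ is rotationally symmetric about a line, and $\E(0)$, $\E(1)$, $\E(2)$ are connected;
\item[(ii)] $\pa\E$ consists of a round $(n-2)$-sphere $S$ and of three disjoint open $(n-1)$-disks of class $C^1$ bounded by $S$, one for each pair of chambers;
\item[(iii)] if $m_1=m_2$, then the disk between $\E(1)$ and $\E(2)$ is flat, and the reflection across its hyperplane exchanges these two chambers.
\end{enumerate}
\end{theorem}

When $n=2$, rotational symmetry about a line means symmetry under the reflection across it. Our second result holds in the whole range of $s$. Here and below, the closure of a chamber is the support of the Lebesgue measure restricted to it.

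\begin{theorem}\label{thm all s}
Let $n\ge2$ and $s\in(0,1)$, and let $\E$ be an isoperimetric $N$-cluster.
\begin{enumerate}
\item[(i)] $\E$ is symmetric across every hyperplane which bisects $\E(1),\dots,\E(N)$. If $N\le n$, there is an affine subspace $L$ of dimension $N-1$ such that every isometry fixing $L$ pointwise preserves each chamber.
\item[(ii)] For each $h=0,\dots,N$ the set $\bigcup_{j\ne h}\overline{\E(j)}$ is connected.
\item[(iii)] For $N=2$, the function $\gamma_s$ is strictly concave on $(0,\infty)^2$.
\end{enumerate}
\end{theorem}

For the classical perimeter, the only minimizer with two chambers is the \emph{standard double bubble}, made of three spherical caps meeting at $120$ degrees. This was proved in \cite{Foisy} for $n=2$, in \cite{HMRR} for $n=3$, and in \cite{RHLS,Rei} for $n\ge4$; see \cite{MN} for a different approach. The classical versions of Theorem \ref{thm all s}(i) and (iii) are due to White and Hutchings \cite{Hut}. The proofs of the double bubble theorem rely on the exact geometry of spheres, and this is lost in the fractional problem. Already for equal volumes, the standard double bubble is not a critical point of $P_s$ for any $s$ (Remark \ref{remark not standard}). Thus uniqueness has to be proved without an explicit candidate.

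The closest work on fractional clusters is that of Cesaroni and Novaga \cite{CN}. They classify the planar minimizing cones for $s$ near $1$, and show that minimizers converge smoothly to classical ones away from the singular set as $s\to1^-$. As they point out, this does not determine the topology near the singular set, and they identify the lack of a regularity theory there as the obstruction. A partial regularity theory for more general surface tensions is developed in \cite{GM}.

Our proof does not need regularity up to the junction. By symmetry, the three chambers of a minimizer meet along a round sphere, which a similarity turns into a fixed sphere $S$. The complement of $S$ is conformal to the product of a hyperbolic space and a circle. In these coordinates the three interfaces are graphs of small slope, and the fractional kernel is a weight times a kernel invariant under rotations of the circle. We join two minimizers by linear interpolation of the graphs. The second derivative of the energy along this path can be estimated from the bound on the slopes alone, even if the interfaces were to spiral into $S$. As $s\to1^-$, a pair of distinct minimizers would then produce a degenerate direction for the standard double bubble, and there is none.

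Theorem \ref{thm main} does not settle the whole problem. The number $s_0$ comes from a compactness argument, and we do not prove that it is independent of $M$. We expect the conclusion to hold for all $s$ and all volumes.

In section \ref{section all s} we prove Theorem \ref{thm all s}. In section \ref{section shape} we determine the shape of minimizers for $s$ near $1$, and in section \ref{section uniqueness} we prove their uniqueness.

\section{Symmetry, connectedness and concavity}\label{section all s}

In this section $s\in(0,1)$ is arbitrary. We identify sets which differ by a null set. We write $u_\E(x)=h$ if $x\in\E(h)$, and $\chi=(1_{\E(0)},\dots,1_{\E(N)})$, so that
\begin{equation}\label{quadratic}
P_s(\E)=\frac12\iint\frac{1_{\{u_\E(x)\ne u_\E(y)\}}}{|x-y|^{n+s}}\,dx\,dy=\frac14\iint\frac{|\chi(x)-\chi(y)|^2}{|x-y|^{n+s}}\,dx\,dy\,.
\end{equation}

\subsection{Reflections}
The next lemma expresses the reflection positivity of the kernel. This property has been used to prove symmetry of minimizers in other nonlocal problems, see \cite{LM,FL}.

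\begin{lemma}\label{lemma reflection}
Let $\E$ be a bounded cluster with $P_s(\E)<\infty$ and let $\Pi$ be a hyperplane. Let $\E^+$ and $\E^-$ be the clusters, symmetric across $\Pi$, which agree with $\E$ on one or the other side of $\Pi$. Then $P_s(\E^+)+P_s(\E^-)\le2P_s(\E)$, with equality only if $\E$ is symmetric across $\Pi$.
\end{lemma}

\begin{proof}
Let $\Pi=\{x_n=0\}$, let $\bar x$ be the reflection of $x$, and set $w(x)=\chi(x)-\chi(\bar x)$ for $x_n>0$. This function is bounded and has bounded support. The interactions inside each half-space cancel, and \eqref{quadratic} gives
\[
2P_s(\E)-P_s(\E^+)-P_s(\E^-)=\int_{\{x_n>0\}}\int_{\{y_n>0\}}\frac{w(x)\cdot w(y)}{|x-\bar y|^{n+s}}\,dx\,dy\,.
\]
The integral converges absolutely because $s<1$. For $t>0$, the Fourier transform of $z\mapsto(|z|^2+t^2)^{-(n+s)/2}$ on $\R^{n-1}$ is a positive multiple of $\int_{|\eta|}^\infty e^{-tr}(r^2-|\eta|^2)^{s/2}dr$, by the integral formula for the Bessel function $K_{(1+s)/2}$. So, denoting by $\hat w$ the transform in the first $n-1$ variables, the right-hand side is a positive multiple of
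\[
\int_{\R^{n-1}}\int_{|\eta|}^\infty(r^2-|\eta|^2)^{s/2}\,\Big|\int_0^\infty\hat w(\eta,t)\,e^{-tr}dt\Big|^2dr\,d\eta\,.
\]
This is non-negative, and by the injectivity of the Laplace transform it vanishes only if $w=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm all s}}
The use of bisecting hyperplanes in steps one and three follows \cite{Hut}. Step two is the argument of Earnshaw's theorem in electrostatics.

\begin{proof}
{\it Step one}: If $\Pi$ bisects all the bounded chambers, then $\E^\pm$ are competitors for $\E$. By Lemma \ref{lemma reflection}, $\E$ is symmetric across $\Pi$. We call such a hyperplane a mirror.

Let $N\le n$, and suppose that $j\le n-N$ mutually orthogonal mirrors have been found. Their intersection has dimension at least $N$. We project the chambers on it and apply the ham sandwich theorem to the $N$ projected measures. This gives one more mirror, orthogonal to the previous ones. We end up with $n-N+1$ orthogonal mirrors, whose intersection $L$ has dimension $N-1$. The product of the corresponding reflections preserves $\E$, and it exchanges the two sides of every hyperplane containing $L$. Hence all these hyperplanes are mirrors, and (i) follows.

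\medskip

\noindent{\it Step two}: Suppose that $\bigcup_{j\ne h}\overline{\E(j)}$ is the union of two disjoint non-empty closed sets $A$ and $B$. Since the complement of a large ball is connected, we may assume that $A$ is compact. Let $w=\chi-e_h$, where $e_h$ is the value of $\chi$ on $\E(h)$. For small $v\in\R^n$, the function $e_h+(w1_A)(\cdot-v)+w1_B$ defines a cluster with the same volumes as $\E$. By \eqref{quadratic} its energy is a constant minus
\[
\int_A\int_B\frac{w(x)\cdot w(y)}{|x+v-y|^{n+s}}\,dx\,dy\,.
\]
We have $w(x)\cdot w(y)\ge0$, and $w(x)\cdot w(y)\ge1$ when $x,y\notin\E(h)$. Since $\Delta|z|^{-n-s}>0$ for $z\neq0$, the energy has negative Laplacian in $v$. It cannot have a minimum at $v=0$, and this proves (ii).

\medskip

\noindent{\it Step three}: Let $N=2$. No minimizer is radially symmetric. Otherwise the outermost sphere in $\pa\E$ would be regular, by the bound on the singular set in \cite{CM}. A thin shell just inside it would belong to a single bounded chamber and would separate the other one from infinity, against (ii).

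The function $\gamma_s$ is continuous, as one sees by rescaling a minimizer and adding a small distant ball. If it is not strictly concave, then on some segment its difference with an affine function attains its minimum at an interior point $m$. So there is $b\in\R^2$ with $0<|b|<|m|$ and
\begin{equation}\label{not concave}
\gamma_s(m+tb)+\gamma_s(m-tb)\ge2\gamma_s(m)\qquad\text{for }|t|\le1\,.
\end{equation}
Let $\E$ be a minimizer with volumes $m$, symmetric about the $x_1$-axis. Define an odd continuous map $F:\mathbb S^2\to\R^2$ by
\[
F_i(\alpha)=\int_{\E(i)}\sgn(\alpha_0+\alpha_1x_1+\alpha_2x_2)\,dx\,.
\]
Reflecting $\E$ across the corresponding hyperplane gives clusters with volumes $m\pm F(\alpha)$. By Lemma \ref{lemma reflection} and \eqref{not concave}, $F$ does not take the values $tb$ with $0<|t|\le1$.

The zeros of $F$ correspond to mirrors, and every mirror contains the barycenter of $\E(1)$. If there were infinitely many zeros, $\E$ would be invariant under all rotations of the $(x_1,x_2)$-plane about the barycenter, and hence radially symmetric. So the zeros are finitely many. Near each of them $F$ omits the direction $b$, so it has winding number zero. We can therefore modify $F$ in small antipodal disks to obtain an odd map without zeros. This contradicts the Borsuk--Ulam theorem.
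\end{proof}

\section{The shape of minimizers for $s$ close to $1$}\label{section shape}

From now on $N=2$ and $s\ge1/2$. The aim of this section is Proposition \ref{prop graphs}, which represents a minimizer by three graphs of small slope.

\subsection{Notation and known results}
Set $c_s=(1-s)/\omega_{n-1}$ and, for $A\subset\R^n$ open,
\[
\PP_s(\E;A)=\frac{c_s}2\int_A\int_A\frac{1_{\{u_\E(x)\ne u_\E(y)\}}}{|x-y|^{n+s}}\,dx\,dy\,,\qquad \PP_1(\E;A)=\frac12\sum_{h=0}^2P(\E(h);A)\,,
\]
where $P$ is the classical perimeter. We omit $A$ when $A=\R^n$, so that $\PP_s(\E)=c_sP_s(\E)$. We write $|\E\Delta\F|$ for the measure of $\{u_\E\ne u_\F\}$. We say that $\E$ is \emph{$\Lambda$-minimal} for $\PP_s$ if
\[
\PP_s(\E)\le\PP_s(\F)+\Lambda\,|\E\Delta\F|\qquad\text{for every cluster }\F\,.
\]
In that case $(\E-x)/r$ is $\Lambda r^s$-minimal. Besides the classical double bubble theorem, we use the following four facts.

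\medskip

\noindent{\bf (F1)} \cite{BBM,Dav,ADPM} If $s_k\to1$ and $\PP_{s_k}(\E_k;B)$ is bounded for each ball $B$, then a subsequence of $\E_k$ converges in $L^1_\loc$ to a partition $\E$, and $\PP_1(\E;B)\le\liminf\PP_{s_k}(\E_k;B)$. For a fixed partition $\F$ of locally finite perimeter, $\PP_s(\F;B)\to\PP_1(\F;B)$. The same holds with $B=\R^n$ for clusters of finite perimeter.

\medskip

\noindent{\bf (F2)} \cite[Lemma 2.10]{CM} If $K^{-1}\le|E|\le K$, $(1-s)P_s(E)\le K$ and $\eta>0$, then at most $C(n,K,\eta)$ balls of radius $2$ cover $E$ up to a set of measure $\eta$.

\medskip

\noindent{\bf (F3)} \cite[Lemma 3.4]{CM} There are $\eta_0(n)>0$ and $r_1(n,\Lambda)>0$ such that, if $\E$ is $\Lambda$-minimal, $r<r_1$ and $|\E(h)\cap B_r(x)|\le\eta_0r^n$, then $|\E(h)\cap B_{r/2}(x)|=0$. The constants in the proof are explicit and uniform for $s\in[1/2,1)$; see also \cite{CN}.

\medskip

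\noindent{\bf (F4)} \cite{CV,CG}, \cite[Theorem 3.4]{FFMMM} There are $\e_0,\alpha,C>0$, depending only on $n$, with the following property. Suppose that no modification $F$ of a set $E$ inside $B_1$ lowers $(1-s)P_s$ by more than $|E\Delta F|$, and that inside $B_1$ we have $\{x_n<-\e_0\}\subset E\subset\{x_n<\e_0\}$. Then in $B_{1/2}$ the set $E$ is the subgraph of a function with $C^{1,\alpha}$-norm at most $C$.

\subsection{Convergence to classical minimizers}
The following lemma is a local version of the convergence results in \cite{ADPM,CN}.

\begin{lemma}\label{lemma compactness}
Let $s_k\to1$, and let $\E_k$ be $\Lambda_k$-minimal for $\PP_{s_k}$, with $\Lambda_k$ bounded. Then a subsequence converges in $L^1_\loc$ to a partition $\E$, and:
\begin{enumerate}
\item[(i)] $\overline{\E_k(h)}\to\overline{\E(h)}$ locally in the Hausdorff sense, for each $h$;
\item[(ii)] near a point where $\E$ consists of two chambers separated by a smooth hypersurface, $\pa\E_k$ is a single graph which converges to this hypersurface in $C^1$;
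\item[(iii)] if $\Lambda_k\to0$, then $\E$ minimizes $\PP_1$ with respect to compact perturbations.
\end{enumerate}
\end{lemma}

\begin{proof}
Giving a ball $B$ to one chamber shows that $\PP_{s_k}(\E_k;B)\le c_{s_k}P_{s_k}(B)+\Lambda_k|B|$. So (F1) gives the convergence, and (F3) gives (i).

In the situation of (ii), the third chamber of $\E_k$ is absent from a fixed ball, by (i). In a smaller ball its interaction with a perturbation is bounded by a constant times the volume of the perturbation. Thus the other two chambers satisfy the minimality assumption of (F4) after a fixed dilation, as in the proof of \cite[Theorem 3.3]{CM}. Now (i) and (F4) give (ii).

For (iii), let $\F=\E$ outside $B_R$ and let $R<R_1<\rho<R_2$. We compare $\E_k$ with the cluster equal to $\F$ in $B_\rho$ and to $\E_k$ outside. For $x\in B_\rho$ and $y\notin B_\rho$ we have
\[
1_{\{u_\F(x)\ne u_{\E_k}(y)\}}\le1_{\{u_{\E_k}(x)\ne u_{\E_k}(y)\}}+1_{\{u_\F(x)\ne u_{\E_k}(x)\}}\,,
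\]
and therefore
\[
\PP_{s_k}(\E_k;B_{R_1})\le\PP_{s_k}(\F;B_{R_2})+\Lambda_k|B_{R_2}|+C\int_{B_\rho\cap\{u_\F\ne u_{\E_k}\}}\frac{(1-s_k)\,dx}{(\rho-|x|)^{s_k}}\,.
\]
We average over $\rho\in(R_1,R_2)$. In the last term, the points of $B_R$ contribute $O(1-s_k)$. The other points contribute at most a constant times $|B_{R_2}\cap\{u_\E\ne u_{\E_k}\}|$, which tends to zero. We conclude by (F1), letting $k\to\infty$ and then $R_2\to R_1$.
\end{proof}

\begin{lemma}\label{lemma convergence}
Let $\bar\E$ be a standard double bubble. Let $s_k\to1$, and let $\E_k$ be isoperimetric for $P_{s_k}$, with $m(\E_k)\to m(\bar\E)$. Then, up to subsequences and isometries, $|\E_k\Delta\bar\E|\to0$. Moreover the clusters $\E_k$ are uniformly bounded, and $\Lambda$-minimal for a fixed $\Lambda$.
\end{lemma}

\begin{proof}
{\it Step one}: Choose $T_1,T_2\in C^\infty_c(\R^n;\R^n)$ with $\int_{\bar\E(i)}{\rm div}\,T_j=\delta_{ij}$, and set $\Phi_b={\rm Id}+b_1T_1+b_2T_2$. By the inverse function theorem there are $\eta,C>0$ with the following property. If $|\F\Delta\bar\E|<\eta$ and $|m'-m(\F)|<\eta$, then $m(\Phi_b(\F))=m'$ for some $b$ with $|b|\le C|m'-m(\F)|$. A change of variables in \eqref{quadratic} then gives
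\begin{equation}\label{volume fixing}
\PP_s(\Phi_b(\F))\le\big(1+C|m'-m(\F)|\big)\,\PP_s(\F)\,,
\end{equation}
with $C$ independent of $s$. Taking $\F=\bar\E$ we find $\limsup\PP_{s_k}(\E_k)\le\PP_1(\bar\E)$.

\medskip

\noindent{\it Step two}: We apply (F2) with $\eta=1,1/2,1/3,\dots$ and pass to a diagonal subsequence along which any two sequences of centers either stay at bounded distance or diverge. By (F1) we obtain at most countably many mutually diverging sequences $x^j_k$ such that $\E_k-x^j_k\to\E^j$ in $L^1_\loc$, with
\[
\sum_jm(\E^j)=m(\bar\E)\,,\qquad\sum_j\PP_1(\E^j)\le\PP_1(\bar\E)\,.
\]
Replace each $\E^j$ by the standard double bubble, or the ball, with the same volumes, and place these far apart. The result is a classical minimizer with volumes $m(\bar\E)$. By the double bubble theorem it is standard, so only one $\E^j$ has non-zero volume, and this one is congruent to $\bar\E$. Since no volume is lost, the convergence holds in $L^1$.

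\medskip

\noindent{\it Step three}: Let $k$ be large and $\PP_{s_k}(\F)\le\PP_{s_k}(\E_k)$. If $|\F\Delta\E_k|<\eta/4$, we apply \eqref{volume fixing} with $m'=m(\E_k)$ and get $\PP_{s_k}(\E_k)\le\PP_{s_k}(\F)+C|\F\Delta\E_k|$. Otherwise the same inequality holds with $C=4\sup_k\PP_{s_k}(\E_k)/\eta$. Uniform boundedness follows from (F3) and the convergence in $L^1$.
\end{proof}

\subsection{Toroidal coordinates}
Write $x=(x_1,\hat x)\in\R\times\R^{n-1}$, and let $S=\{x_1=0,\,|\hat x|=1\}$. Let $\HH$ be the hyperbolic space of dimension $n-1$, parametrized by $\xi\in\R^{n-1}$ through the hyperboloid $\xi\mapsto(\sqrt{1+|\xi|^2},\xi)$. We denote by $d\xi$ its volume element, by $d=d(\xi,\xi')$ its distance, and by $\tau=d(0,\xi)$ the radial variable, so that $|\xi|=\sinh\tau$. For $\s\in\R/2\pi\mathbb Z$ set
\[
X(\xi,\s)=\Om\,(\sin\s,\xi)\,,\qquad\Om=\Om(\xi,\s)=\frac1{\cosh\tau-\cos\s}\,.
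\]
The map $X$ is a conformal diffeomorphism, with factor $\Om$, from $\HH\times\R/2\pi\mathbb Z$ minus the point $(0,0)$ onto $\R^n\setminus S$. The point $(0,0)$ corresponds to infinity, and $\tau=\infty$ corresponds to $S$. Primes will denote values at a second point $(\xi',\theta)$. A direct computation gives $dx=\Om^n\,d\xi\,d\s$ and
\begin{equation}\label{distance}
|X-X'|^2=\Om\,\Om'D^2\,,\qquad D^2=2\big(\cosh d-\cos(\s-\theta)\big)\,.
\end{equation}
As a function of $x$, $\Om$ is half the product of the least and the greatest distance from $x$ to $S$. In particular it is locally Lipschitz in $\R^n$.

The level sets of $\s$ are the spherical caps bounded by $S$, and $\{\s=\pi\}$ is the flat disk. Given functions $f_1<f_2<f_3<f_1+2\pi$ on $\HH$, let $\E[f]$ be the partition with
\[
\E[f](1)=X(\{f_1<\s<f_2\})\,,\qquad\E[f](2)=X(\{f_2<\s<f_3\})\,.
\]
Every standard double bubble is similar to $\bar\E=\E[\bs]$ for a constant triple
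\[
\bs=\Big(\bs_1,\ \bs_1+\frac{2\pi}3,\ \bs_1+\frac{4\pi}3\Big)\,,\qquad0<\bs_1<\frac{2\pi}3\,.
\]
Given $\bs$ and a small $\e>0$, let $\G_\e$ be the convex set of the triples $f$ of radial Lipschitz functions on $\HH$ such that
\[
{\rm Lip}\,f_j\le\e\,,\qquad|f_j(0)-\bs_j|\le\e\,,\qquad\sup_\HH\Big|f_{i+1}-f_i-\frac{2\pi}3\Big|\le\e
\]
for $j=1,2,3$ and $i=1,2$. The functions $f_j$ may be unbounded, in which case the interfaces spiral into $S$.

\begin{proposition}\label{prop graphs}
Let $s_k\to1$, and let $\E_k$ be isoperimetric for $P_{s_k}$. Assume that the ratio of the two volumes of $\E_k$ converges to that of $\E[\bs]$. Then, for every $\e>0$ and all large $k$, $\E_k$ is similar to $\E[f]$ for some $f\in\G_\e$ of class $C^1$.
\end{proposition}

\begin{proof}
It is enough to prove this along a subsequence.

\medskip

\noindent{\it Step one}: After rescaling we are in the situation of Lemma \ref{lemma convergence}. By Theorem \ref{thm all s}, each $\E_k$ has an axis of symmetry. These axes converge to the only axis of $\bar\E$, so we may assume that they all coincide with the $x_1$-axis.

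Let $p=e_2\in S$. In the $(x_1,x_2)$-plane take a small triangle around $p$, with one vertex inside each chamber of $\bar\E$, such that each side meets the closures of only two chambers. By Lemma \ref{lemma compactness}(i), the closed sets $\overline{\E_k(h)}$ satisfy on this triangle the assumptions of the Knaster--Kuratowski--Mazurkiewicz lemma. Hence they have a common point $p_k$, and $p_k\to p$. After a translation along the axis and a dilation, both tending to the identity, we have $p_k=p$.

\medskip

\noindent{\it Step two}: Let $r_k\to0$ be arbitrary. By Lemma \ref{lemma compactness}, a subsequence of $(\E_k-p)/r_k$ converges to a partition which minimizes $\PP_1$ with respect to compact perturbations. By (F3), the origin lies in the closure of each of its three chambers. By the rotational symmetry of $\E_k$, it has the form $Y\times\R^{n-2}$, where $Y$ is a minimizing partition of the $(x_1,x_2)$-plane.

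The boundary of $Y$ is a locally finite union of segments meeting in threes at $120$ degrees \cite[Chapter 30]{Mag}, and the origin is a junction. The ratio $\PP_1(Y;B_r)/r$ is non-decreasing, and equals $3$ for small $r$. It is at most $3$ at infinity, since a blow-down of $Y$ is a minimizing cone. So the ratio is constant, and $Y$ is a cone. It consists of three sectors of $120$ degrees, one for each chamber.

\medskip

\noindent{\it Step three}: We claim that for large $k$ and every $\tau_0\ge0$ the following holds in the region $\{|\tau-\tau_0|<1\}$. The set $\pa\E_k$ consists of three radial $C^1$ graphs of slope at most $\e$. They cut each circle $\{\xi\}\times\R/2\pi\mathbb Z$ into three arcs, one in each chamber, whose lengths are within $\e$ of $2\pi/3$.

Suppose that this fails at $\tau_0=\tau_k$ along a subsequence. If $\tau_k$ is bounded, we contradict Lemma \ref{lemma compactness}(i) and (ii), applied to $\E_k\to\bar\E$. If $\tau_k\to\infty$, we apply them to the sequence of step two with $r_k=e^{-\tau_k}$. This is again a contradiction, because in the $(x_1,x_2)$-plane
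\[
X-p=2e^{-\tau}(\sin\s,\cos\s)+O(e^{-2\tau})\qquad\text{as }\tau\to\infty\,,
\]
together with first derivatives. The claim follows. The local graphs fit together into three functions on $\HH$, whose values at $0$ converge to $\bs_j$.
\end{proof}

\section{Uniqueness theorem}\label{section uniqueness}

We fix $\bs$ and set $\Om_j=\Om(\cdot,\bs_j)$, $\bar m=m(\bar\E)$, $\bar\PP=\PP_1(\bar\E)$ and
\[
\varrho(\xi)=\frac1{\cosh\tau}\,.
\]
Since spheres in $\HH$ have area of order $e^{(n-2)\tau}$ for large $\tau$, the function $(1+\tau)^2\varrho^{\,n-1}$ is integrable. Constants denoted by $C$ depend only on $n$ and $\bs$.

\subsection{The second variation at the standard double bubble}
For $\s\in(0,2\pi)$ let
\[
A(\s)=\int_\HH\Om^{n-1}d\xi\,,\qquad v(\s)=\int_\HH\Om^n\,d\xi\,,\qquad V(\s)=\int_\pi^\s v\,.
\]
Thus $A$ is the area of a cap, and $V$ is the signed volume between the cap and the flat disk. A subscript $j$ denotes the value at $\bs_j$, so that $\bar m_i=V_{i+1}-V_i$. We have $\pa_\s\Om^{n-1}=-(n-1)\sin\s\,\Om^n$. The divergence theorem gives the first of the following identities, and differentiating it gives the second:
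\begin{equation}\label{caps}
A+nV\sin\s=-\omega_{n-1}\cos\s\,,\qquad nV\cos\s=(\omega_{n-1}-v)\sin\s\,.
\end{equation}
Since $\sum_je^{i\bs_j}=0$, it follows that
\begin{equation}\label{classical energy}
\bar\PP=-n\sum_jV_j\sin\bs_j\,.
\end{equation}
Set $\bar\mu_j=-(n-1)\sin\bs_j$. The cap $\{\s=\bs_j\}$ is a critical point of its area minus $\bar\mu_j$ times its signed volume. The graph of a function $f$ has area $\int\Om^{n-1}\sqrt{1+|\nabla f|^2}\,d\xi$, and
\begin{equation}\label{potential}
\pa_\s^2\Om^{n-1}-\bar\mu_j\,\pa_\s\Om^n=-(n-1)\cos\bs_j\,\Om^n\qquad\text{at }\s=\bs_j\,.
\end{equation}
So the second variation at this critical point is
\[
Q_j(\psi)=\int_\HH\Om_j^{n-1}|\nabla\psi|^2-(n-1)\cos\bs_j\int_\HH\Om_j^n\,\psi^2\,.
\]
The nondegeneracy of standard double bubbles is known \cite{DM}. We give a direct proof of the form of it that we need.

\begin{lemma}\label{lemma classical}
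Let $\psi_1,\psi_2,\psi_3$ satisfy $\int_\HH\varrho^{\,n-1}(|\nabla\psi_j|^2+\psi_j^2)<\infty$, and suppose that for some $\kappa\in\R$
\begin{equation}\label{constraint}
\int_\HH\Om_{i+1}^n\psi_{i+1}-\int_\HH\Om_i^n\psi_i=n\,\kappa\,\bar m_i\,,\qquad i=1,2\,.
\end{equation}
If $\sum_jQ_j(\psi_j)+(n-1)\bar\PP\kappa^2\le0$, then $\psi=0$ and $\kappa=0$.
\end{lemma}

\begin{proof}
{\it Step one}: Write $\psi_j=z_j+\psi_j^\perp$, with $z_j$ constant and $\int\Om_j^n\psi_j^\perp=0$. Then $Q_j(\psi_j)=Q_j(z_j)+Q_j(\psi_j^\perp)$. We claim that $Q_j(\psi_j^\perp)>0$ unless $\psi_j^\perp=0$.

This is clear if $\cos\bs_j\le0$. Otherwise the cap $\Sigma$ lies on a sphere of radius $1/|\sin\bs_j|$. The normal displacement $\phi=\Om_j\psi_j^\perp$ belongs to $H^1_0(\Sigma)$, as one sees by cutting off in $\tau$, and it has zero mean on $\Sigma$. The usual formula for the second variation gives
\[
Q_j(\psi_j^\perp)=\int_\Sigma|\nabla\phi|^2-(n-1)\sin^2\bs_j\;\phi^2\,.
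\]
We extend $\phi$ by zero to the whole sphere. By the Poincar\'e inequality this quantity is positive unless $\phi$ is a first spherical harmonic. Such a function cannot vanish on an open set unless it is zero.

\medskip

\noindent{\it Step two}: The constants $z_j$ satisfy \eqref{constraint}, which means that $v_jz_j=n\kappa V_j+\beta$ for some $\beta\in\R$. Consider the quadratic form
\[
q(\kappa,\beta)=\bar\PP\kappa^2-\sum_jv_jz_j^2\cos\bs_j=\bar\PP\kappa^2+\frac1{n-1}\sum_jQ_j(z_j)\,.
\]
It suffices to show that $q$ is positive definite.

Given $(\kappa,\beta)$, take a curve of constant triples through $\bs$, with initial velocity $z$ and volumes $\ell(t)^n\bar m$, where $\ell(0)=1$ and $\ell'(0)=\kappa$. By the double bubble theorem the perimeter along this curve is at least $\ell^{n-1}\bar\PP$. Since $\sum_j\bar\mu_j=0$, \eqref{classical energy} shows that $\sum_j\bar\mu_jV$ equals $\frac{n-1}n\ell^n\bar\PP$ along it. Hence
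\[
\sum_j(A-\bar\mu_jV)\ge\Big(\ell^{n-1}-\frac{n-1}n\,\ell^n\Big)\bar\PP\,,
\]
with equality at $t=0$. Taking second derivatives we get $q\ge0$.

If $q(\kappa,\beta)=0$, then both partial derivatives of $q$ vanish. By \eqref{caps} and \eqref{classical energy},
\[
\pa_\beta q=-2\sum_jz_j\cos\bs_j\,,\qquad\pa_\kappa q=-2\,\omega_{n-1}\sum_jz_j\sin\bs_j\,.
\]
So $\sum_jz_je^{i\bs_j}=0$, that is, $z_1=z_2=z_3$. Then \eqref{constraint} reads
\[
z_1(v_2-v_1)=n\kappa\bar m_1\,,\qquad z_1(v_3-v_2)=n\kappa\bar m_2\,.
\]
Now $v$ is an increasing function of $\cos\s$, and $\cos\bs_2<-1/2<\min\{\cos\bs_1,\cos\bs_3\}$. Thus $v_2-v_1<0<v_3-v_2$, which forces $z_1=\kappa=\beta=0$.
\end{proof}

\subsection{The second variation of the fractional energy}
Fix $\delta\in(0,1/10)$ such that, for small $\e$ and $f\in\G_\e$, the three graphs are at distance at least $10\,\delta$ from each other and from the point $(0,0)$, in the product metric. We write $\PP(f)=\PP_s(\E[f])$ and $m(f)=m(\E[f])$. A \emph{variation} is a triple $\psi$ of radial Lipschitz functions on $\HH$ whose differences are bounded. We set
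\[
\|\psi\|^2=\int_\HH|\psi|^2\varrho^{\,n-s}d\xi\,,\qquad[\psi]^2=c_s\iint_{\{d<\delta/4\}}\frac{|\psi(\xi)-\psi(\xi')|^2}{d^{\,n+s}}\,\varrho(\xi)^{n-s}\,d\xi\,d\xi'\,.
\]
Both quantities are finite. In the next lemma all limits are taken as $(s,\e)\to(1,0)$, and they are uniform in $f$ and $\psi$. For a single smooth set, the second variation of $P_s$ is computed in \cite{DPW,FFMMM}. Here we need a form of it which involves only the slopes of the interfaces.

\begin{lemma}\label{lemma expansion}
Let $f\in\G_\e$. On any finite-dimensional space of variations, $\PP$ is of class $C^2$ near $f$. We have $\PP(f)\to\bar\PP$, and the derivative of $\PP$ with respect to a constant added to $f_j$ tends to $\bar\mu_jv_j$. Moreover
\begin{equation}\label{hessian}
\frac{d^2}{dt^2}\Big|_{t=0}\PP(f+t\psi)=\sum_{j=1}^3\Big(\DD_j(\psi_j)+\int_\HH U_j\,\psi_j^2\Big)+o(1)\big(\|\psi\|^2+[\psi]^2\big)\,,
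\end{equation}
where:
\begin{enumerate}
\item[(i)] $|U_j|\le C\varrho^{\,n-s+1}$, and $U_j\to\pa_\s^2\Om^{n-1}(\cdot,\bs_j)$ locally uniformly;
\item[(ii)] $\DD_j(\psi_j)=\iint K_j\,(\psi_j(\xi)-\psi_j(\xi'))^2\,d\xi\,d\xi'$ with $K_j\ge0$, and $[\psi_j]^2\le C\,\DD_j(\psi_j)$;
\item[(iii)] $K_j/(c_s\,\Om_j^{n-1}d^{-n-s})\to1$ as $(s,\e,d)\to(1,0,0)$, locally uniformly in $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $W=\Om^{(n-s)/2}$. By \eqref{quadratic} and \eqref{distance},
\[
\PP(f)=\frac{c_s}2\iint1_{\{u\ne u'\}}\,\frac{W\,W'}{D^{n+s}}\,,
\]
where $u$ labels the chambers and both integrals are over $\HH\times\R/2\pi\mathbb Z$. The bounded chambers, and the $5\delta$-neighborhoods of the graphs, correspond to a fixed bounded subset of $\R^n$. There we have
\begin{equation}\label{weights}
C^{-1}\varrho\le\Om\le C\varrho\,,\qquad|\pa_\s W|+|\pa_\s^2W|\le C\varrho\,W\,.
\end{equation}
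Let $0\le\zeta\le1$ be smooth, with $\zeta=1$ on $[0,\delta/2]$ and $\zeta=0$ on $[\delta,\infty)$. We split $\PP$ by inserting the factors $1-\zeta(D)$ and $\zeta(D)$.

\medskip

\noindent{\it Step one}: We estimate the part $\mathcal R$ with kernel $J=(1-\zeta(D))D^{-n-s}$. Note that $J+|\pa_\s J|\le C(1+D)^{-n-s}$. Let $x=X(\xi,\s)$ lie in the bounded set above. Since $\Om$ is locally Lipschitz, $\Om(x)+|x-y|\le C(\sqrt{\Om(x)\Om(y)}+|x-y|)$ for every $y$. By \eqref{distance},
\begin{equation}\label{schur}
\int\frac{W'\,d\xi'\,d\theta}{(1+D)^{n+s}}=\int_{\R^n}\frac{\Om(x)^{(n+s)/2}\,dy}{\big(\sqrt{\Om(x)\Om(y)}+|x-y|\big)^{n+s}}\le C\,W\,.
\end{equation}
We have $\Om\ge\varrho/2$ everywhere, and $1+D$ changes by a bounded factor as $\theta$ varies. So \eqref{schur} also bounds the integral of $W'(1+D)^{-n-s}\,d\xi'$ along each graph.

Along $f+t\psi$, the first derivative of $\mathcal R$ is
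\[
c_s\sum_j\int_\HH\psi_j\,W\Big(\int\chi_j'\,W'J\,d\xi'\,d\theta\Big)d\xi\,.
\]
Here $\s$ is evaluated on the $j$-th graph, and $\chi_j$ is the indicator of the chamber above that graph minus the indicator of the chamber below it. A further derivative produces terms of two kinds. In the first, $\psi_jWJ$ is replaced by $\psi_j^2\,\pa_\s(WJ)$. The second kind consists of bounded multiples of $c_s\iint\psi_j(\xi)\psi_i(\xi')WW'J\,d\xi\,d\xi'$, taken along two graphs. Using \eqref{weights}, \eqref{schur} and $2|\psi_j\psi_i|\le\psi_j^2+\psi_i^2$, we obtain
\[
|\mathcal R|\le Cc_s\,,\qquad\Big|\frac{d\mathcal R}{dt}\Big|\le Cc_s\|\psi\|\,,\qquad\Big|\frac{d^2\mathcal R}{dt^2}\Big|\le Cc_s\|\psi\|^2\,.
\]
So $\mathcal R$ contributes only to the error terms.

\medskip

\noindent{\it Step two}: Two points with $D<\delta$ lie in different chambers exactly when they are on opposite sides of one graph. So the remaining part of $\PP$ is a sum of three terms, one for each graph. We fix $j$ and write $f,\psi$ for $f_j,\psi_j$.

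Let $k(d,\s-\theta)=c_s\zeta(D)D^{-n-s}$ for $|\s-\theta|\le\pi$, and $k=0$ otherwise. For fixed $\xi\ne\xi'$ with $d<\delta$, and a weight $w(\s,\theta)$, define
\[
T[w](a,b)=\frac12\iint_{\R^2}\big|1_{\{\s<a\}}-1_{\{\theta<b\}}\big|\,w(\s,\theta)\,k(d,\s-\theta)\,d\s\,d\theta\,.
\]
The term under consideration is $\iint T[w_0](f(\xi),f(\xi'))\,d\xi\,d\xi'$, where $w_0=WW'$. With $\pa=\pa_\s+\pa_\theta$, we have
\begin{gather}
(\pa_a+\pa_b)T[w]=T[\pa w]\,,\qquad\pa_a\pa_bT[w]=-w(a,b)\,k(d,a-b)\,,\label{T identities}\\
\pa_aT[w]=\frac12\int_\R\sgn(\theta-b)\,w(a,\theta)\,k(d,a-\theta)\,d\theta\,.\nonumber
\end{gather}
In the last integral, replacing $\sgn(\theta-b)$ by $\sgn(\theta-a)$ changes the integrand on an interval of length $|a-b|$. After this replacement we may subtract $w(a,a)$ from the weight, because $k$ is even. When $|a-b|\le\e d$ this gives
\begin{equation}\label{T bound}
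|\pa_aT[w]|+|\pa_bT[w]|\le Cc_s\|w\|_{C^1}\,(\e+d)\,d^{\,1-n-s}\,.
\end{equation}

Put $a=f(\xi)+t\psi$ and $b=f(\xi')+t\psi'$, where $\psi=\psi(\xi)$ and $\psi'=\psi(\xi')$. By \eqref{T identities},
\begin{align}
\frac d{dt}T[w_0]&=\tfrac12(\pa_a-\pa_b)T[w_0]\,(\psi-\psi')+\tfrac12T[\pa w_0]\,(\psi+\psi')\,,\label{first}\\
\frac{d^2}{dt^2}T[w_0]&=w_0\,k\,(\psi-\psi')^2+\tfrac12(\pa_a-\pa_b)T[\pa w_0]\,(\psi^2-\psi'^2)\label{second}\\
&\quad+\tfrac12T[\pa^2w_0]\,(\psi^2+\psi'^2)\,.\nonumber
\end{align}
For small $t$ both expressions are bounded by a multiple of $(1+\tau)^2\varrho^{\,n-s}d^{\,2-n-s}$, which is integrable on $\{d<\delta\}$. This justifies differentiation under the integral sign, and the same argument applies to several variations at once.

\medskip

\noindent{\it Step three}: We examine these terms at $t=0$. The first term of \eqref{second} defines $K_j=w_0(a,b)\,k(d,a-b)$. Properties (ii) and (iii) follow from \eqref{weights} and $|a-b|\le\e d$.

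For the second term we use \eqref{T bound} and $\|\pa w_0\|_{C^1}\le C\varrho^{\,n-s}$. The region $\{d\ge\delta/4\}$ contributes at most $Cc_s\|\psi\|^2$. By the Cauchy--Schwarz inequality, the rest is at most
\[
C\,[\psi]\,\|\psi\|\,\Big(c_s\int_0^\delta(\e+r)^2r^{-s}dr\Big)^{1/2}\le C\big(\e+\sqrt{1-s}\big)\,[\psi]\,\|\psi\|\,.
\]

By symmetry in $\xi$ and $\xi'$, the third term integrates to $\int U_j\psi^2$, where $U_j=\int T[\pa^2w_0]\,d\xi'$. To find its limit, fix $\xi$ and consider the measure $\frac12|1_{\{\s<a\}}-1_{\{\theta<b\}}|\,k\,d\s\,d\theta\,d\xi'$. Its mass is
\[
\frac12\int_\HH\int_\R|r-(a-b)|\,k(d,r)\,dr\,d\xi'=\frac12\int_\HH\int_\R|r|\,k(d,r)\,dr\,d\xi'+O(\e)\,.
\]
This tends to $1$, because $\frac{c_s}2\int_{B_R}|z_n|\,|z|^{-n-s}dz=R^{1-s}$ for the ball $B_R\subset\R^n$. The part of the mass where $d+|\s-a|+|\theta-a|$ exceeds a fixed positive number is $O(1-s)$. Therefore
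\[
\int_\HH T[\pa^iw_0]\,d\xi'\to\pa_\s^i\Om^{n-1}(\xi,\bs_j)\qquad\text{locally uniformly, for }i=0,1,2\,.
\]
By \eqref{weights} these functions are bounded by $C\varrho^{\,n-s}$, and by $C\varrho^{\,n-s+1}$ if $i\ge1$. The case $i=2$ gives (i). By dominated convergence, the case $i=0$ gives $\PP(f)\to\bar\PP$. The case $i=1$, together with \eqref{first} for constant $\psi$, gives the limit $\int\pa_\s\Om^{n-1}(\cdot,\bs_j)=\bar\mu_jv_j$ of the first derivative.
\end{proof}

The next inequality, of Hardy type, prevents variations from concentrating at the junction.

\begin{lemma}\label{lemma hardy}
For every radial Lipschitz function $\psi$ on $\HH$ and every $s\in[1/2,1)$,
\[
\|\psi\|^2\le C\,[\psi]^2+C\int_{\{\tau<4\}}\psi^2\,d\xi\,.
\]
\end{lemma}

\begin{proof}
We regard $\psi$ as a function of $\tau$, and set $|g|_*^2=\int_1^\infty g^2e^{-(2-s)\tau}d\tau$. This is comparable to $\int_{\{\tau>1\}}g^2\varrho^{\,n-s}d\xi$. If $\tau(\xi)\ge1$ and $0<h<\delta/8$, the points of the sphere of radius $\tau(\xi)+h$ within distance $2h$ of $\xi$ form a set of $(n-2)$-dimensional measure at least $h^{n-2}/C$. Hence
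\[
c_s\int_0^{\delta/8}|\psi(\cdot+h)-\psi|_*^2\,\frac{dh}{h^{2+s}}\le C\,[\psi]^2\,.
\]
Let $g=\varphi\psi$, where $\varphi$ is a smooth cutoff equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. Then $|g(\cdot+h)|_*=e^{(2-s)h/2}|g|_*\ge(1+h/2)|g|_*$, so that
\[
\frac h2\,|g|_*\le|g(\cdot+h)-g|_*\le|\psi(\cdot+h)-\psi|_*+Ch\,\|\psi\|_{L^2(\{\tau<4\})}\,.
\]
We square, multiply by $c_sh^{-2-s}$ and integrate in $h$. The lemma follows because $c_s\int_0^{\delta/8}h^{-s}dh$ is bounded above and below by positive constants.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proposition}\label{prop uniqueness}
There are $\e>0$ and $s_1<1$, depending on $n$ and $\bs$, with the following property. If $s\in(s_1,1)$, $f,g\in\G_\e$, and $\E[f]$ and $\E[g]$ are isoperimetric clusters with proportional volume vectors, then $f=g$.
\end{proposition}

\begin{proof}
Otherwise there are sequences $s\to1$ and $\e\to0$, and pairs $f\ne g$ as in the statement. We omit the index of the sequence. The difference $\psi=g-f$ is a variation. Since minimality is preserved by dilations, there is $\ell\to1$ with
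\begin{equation}\label{scaling}
m(g)=\ell^n\,m(f)\,,\qquad\PP(g)=\ell^{n-s}\,\PP(f)\,.
\end{equation}

\noindent{\it Step one}: We regard $\PP$ and $m$ as functions of $(t,z_1,z_3)$ through the triple $f+t\psi+(z_1,0,z_3)$. At the origin, $\pa m/\pa z$ is diagonal and converges to the matrix with entries $-v_1$ and $v_3$. So we can define $\lambda\in\R^2$ by $\pa_z\PP=\lambda\cdot\pa_zm$. Set
\[
\LL(t)=\PP(f+t\psi)-\lambda\cdot m(f+t\psi)\,.
\]
By Lemma \ref{lemma expansion}, and since $\sum_j\bar\mu_j=0$,
\begin{equation}\label{multipliers}
(\mu_1,\mu_2,\mu_3):=(-\lambda_1,\ \lambda_1-\lambda_2,\ \lambda_2)\to(\bar\mu_1,\bar\mu_2,\bar\mu_3)\,.
\end{equation}
Since $\E[f]$ minimizes $\PP$ at fixed volumes, the Lagrange multiplier rule gives $\LL'(0)=0$. Along a curve $z(r)$ with $t=0$ and volumes $r^nm(f)$ we have $\PP\ge r^{n-s}\PP(f)$, with equality at $r=1$. Differentiating at $r=1$, we find $n\,\lambda\cdot m(f)=(n-s)\PP(f)$. Hence, by \eqref{scaling},
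\[
\LL(1)-\LL(0)=\PP(f)\Big(\ell^{n-s}-1-\frac{n-s}n(\ell^n-1)\Big)=-\Big(\frac{n-1}2\,\bar\PP+o(1)\Big)(\ell-1)^2\,.
\]
By Taylor's formula there is $t_*\in(0,1)$ with
\begin{equation}\label{mean value}
\LL''(t_*)+\big((n-1)\bar\PP+o(1)\big)(\ell-1)^2=0\,.
\end{equation}

\noindent{\it Step two}: The first identity in \eqref{scaling} says that, for $i=1,2$,
\begin{equation}\label{volumes}
\int_\HH\Big(\int_{f_{i+1}}^{g_{i+1}}\Om^n\,d\s-\int_{f_i}^{g_i}\Om^n\,d\s\Big)d\xi=(\ell^n-1)\,m_i(f)\,.
\end{equation}
In particular $|\ell-1|\le C\int\varrho^n|\psi|\le C\|\psi\|$. Let $\nu>0$ be given by $\nu^2=\|\psi\|^2+[\psi]^2$, and set $\tilde\psi=\psi/\nu$. Up to a subsequence, $(\ell-1)/\nu\to\kappa\in\R$.

We apply Lemma \ref{lemma expansion} at $f+t_*\psi\in\G_\e$ and divide \eqref{mean value} by $\nu^2$. This gives
\begin{equation}\label{key}
\sum_j\DD_j(\tilde\psi_j)+\sum_j\int_\HH\tilde U_j\,\tilde\psi_j^2+(n-1)\bar\PP\kappa^2\to0\,,
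\end{equation}
where $\tilde U_j=U_j-\mu_j\,\pa_\s\Om^n(\cdot,f_j+t_*\psi_j)$. By \eqref{potential} and \eqref{multipliers},
\[
\tilde U_j\to-(n-1)\cos\bs_j\,\Om_j^n\quad\text{locally uniformly}\,,\qquad|\tilde U_j|\le C\varrho^{\,n-s+1}\,.
\]

\noindent{\it Step three}: We recall a result of \cite[Theorem 4]{BBM} and \cite{Pon}. Let $B$ be a ball of $\R^{n-1}$ and $s\to1$. A sequence which is bounded in $L^2(B)$, and for which $c_s\int_B\int_B|\phi(x)-\phi(y)|^2|x-y|^{-n-s}$ is bounded, is precompact in $L^2(B)$. Along a converging subsequence, the lower limit of these integrals is at least the Dirichlet integral of the limit.

We apply this in small normal coordinate balls of $\HH$, using Lemma \ref{lemma expansion}(ii) and (iii). Up to a subsequence, $\tilde\psi\to\phi$ in $L^2_\loc(\HH)$, with
\[
\int_\HH\varrho^{\,n-1}|\phi|^2\le1\,,\qquad\int_\HH\Om_j^{n-1}|\nabla\phi_j|^2\le\liminf\DD_j(\tilde\psi_j)\,.
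\]
Since $\|\tilde\psi\|\le1$ and $\varrho\to0$ at infinity, the bound on $\tilde U_j$ makes the tails of the integrals $\int\tilde U_j\tilde\psi_j^2$ uniformly small. So these integrals converge, and \eqref{key} yields
\[
\sum_jQ_j(\phi_j)+(n-1)\bar\PP\kappa^2\le0\,.
\]
In the same way, dividing \eqref{volumes} by $\nu$, we see that $\phi$ and $\kappa$ satisfy \eqref{constraint}. By Lemma \ref{lemma classical}, $\phi=0$ and $\kappa=0$.

Now \eqref{key} shows that $\DD_j(\tilde\psi_j)\to0$, and thus $[\tilde\psi]\to0$. Since $\tilde\psi\to0$ in $L^2_\loc$, Lemma \ref{lemma hardy} gives $\|\tilde\psi\|\to0$. This contradicts $\|\tilde\psi\|^2+[\tilde\psi]^2=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Suppose that the conclusion fails along a sequence $s_k\to1$. We may assume that the ratios of the volumes converge to that of some $\E[\bs]$. Let $\e$ be given by Proposition \ref{prop uniqueness}.

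By Proposition \ref{prop graphs}, for large $k$ every minimizer is similar to $\E[f]$ for some $f\in\G_\e$ of class $C^1$. This proves (i) and (ii). By Proposition \ref{prop uniqueness}, two minimizers with the same volumes correspond to the same $f$. They are therefore similar, and hence congruent.

If the volumes are equal, then $\bs=(\pi/3,\pi,5\pi/3)$. Reflecting $\E[f]$ across $\{x_1=0\}$ and exchanging the two bounded chambers gives the minimizer associated with $(2\pi-f_3,\,2\pi-f_2,\,2\pi-f_1)\in\G_\e$. This triple must be $f$. So $f_2\equiv\pi$ and $f_1+f_3\equiv2\pi$, which is (iii). Thus the conclusion holds for large $k$, a contradiction.
\end{proof}

\begin{remark}\label{remark not standard}
For no $s\in(0,1)$ is the standard double bubble with equal volumes a critical point of $P_s$. At a critical point, the principal value
\[
H(x)=\int_{\R^n}\frac{1_{\E(0)}(y)-1_{\E(1)}(y)}{|x-y|^{n+s}}\,dy
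\]
is constant along the interface between $\E(0)$ and $\E(1)$. Let $B=B_1(0)$, $B'=B_1(e_1)$ and $Z=B\cap\{y_1>1/2\}$. The standard double bubble has $\E(1)=B\setminus Z$ and $\E(0)=(B\cup B')^c$, so that
\[
1_{\E(0)}-1_{\E(1)}=(1_{B^c}-1_B)+1_Z-1_{B'\setminus B}\,.
\]
The inversion in $\pa B$ maps $Z$ onto $B'\setminus B$. Hence, for $x\in\pa B$ with $x_1<1/2$,
\[
H(x)={\rm const}-\int_Z\frac{|y|^{s-n}-1}{|x-y|^{n+s}}\,dy\,.
\]
The numerator is positive and radial, and $Z$ meets each sphere centered at $0$ in a cap around $e_1$. So $H$ is a strictly decreasing function of $x_1$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ADPM} L. Ambrosio, G. De Philippis, L. Martinazzi, \emph{Gamma-convergence of nonlocal perimeter functionals}, Manuscripta Math. 134 (2011), 377--403.

\bibitem{BBM} J. Bourgain, H. Brezis, P. Mironescu, \emph{Another look at Sobolev spaces}, in: Optimal control and partial differential equations, IOS Press, 2001, 439--455.

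\bibitem{CRS} L. Caffarelli, J.-M. Roquejoffre, O. Savin, \emph{Nonlocal minimal surfaces}, Comm. Pure Appl. Math. 63 (2010), 1111--1144.

\bibitem{CV} L. Caffarelli, E. Valdinoci, \emph{Regularity properties of nonlocal minimal surfaces via limiting arguments}, Adv. Math. 248 (2013), 843--871.

\bibitem{CG} M. C. Caputo, N. Guillen, \emph{Regularity for non-local almost minimal boundaries and applications}, arXiv:1003.2470.

\bibitem{CN} A. Cesaroni, M. Novaga, \emph{Nonlocal minimal clusters in the plane}, Nonlinear Anal. 199 (2020); arXiv:1910.03429.

\bibitem{CM} M. Colombo, F. Maggi, \emph{Existence and almost everywhere regularity of isoperimetric clusters for fractional perimeters}, Nonlinear Anal. 153 (2017), 243--274; arXiv:1605.05641.

\bibitem{Dav} J. D\'avila, \emph{On an open question about functions of bounded variation}, Calc. Var. Partial Differential Equations 15 (2002), 519--527.

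\bibitem{DPW} J. D\'avila, M. del Pino, J. Wei, \emph{Nonlocal $s$-minimal surfaces and Lawson cones}, J. Differential Geom. 109 (2018), 111--175.

\bibitem{DM} G. Di Matteo, \emph{Nondegeneracy of standard double bubbles}, Proc. Amer. Math. Soc. 147 (2019).

\bibitem{FFMMM} A. Figalli, N. Fusco, F. Maggi, V. Millot, M. Morini, \emph{Isoperimetry and stability properties of balls with respect to nonlocal energies}, Comm. Math. Phys. 336 (2015), 441--507.

\bibitem{Foisy} J. Foisy, M. Alfaro, J. Brock, N. Hodges, J. Zimba, \emph{The standard double soap bubble in $\R^2$ uniquely minimizes perimeter}, Pacific J. Math. 159 (1993), 47--59.

\bibitem{FL} R. L. Frank, E. H. Lieb, \emph{Inversion positivity and the sharp Hardy--Littlewood--Sobolev inequality}, Calc. Var. Partial Differential Equations 39 (2010), 85--99.

\bibitem{FS} R. L. Frank, R. Seiringer, \emph{Non-linear ground state representations and sharp Hardy inequalities}, J. Funct. Anal. 255 (2008), 3407--3430.

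\bibitem{GM} T. Gabard, V. Millot, \emph{Fractional multi-phase transitions and nonlocal minimal partitions}, arXiv:2506.20226.

\bibitem{Hut} M. Hutchings, \emph{The structure of area-minimizing double bubbles}, J. Geom. Anal. 7 (1997), 285--304.

\bibitem{HMRR} M. Hutchings, F. Morgan, M. Ritor\'e, A. Ros, \emph{Proof of the double bubble conjecture}, Ann. of Math. 155 (2002), 459--489.

\bibitem{LM} O. Lopes, M. Mari\c s, \emph{Symmetry of minimizers for some nonlocal variational problems}, J. Funct. Anal. 254 (2008), 535--592.

\bibitem{Mag} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem{MN} E. Milman, J. Neeman, \emph{The structure of isoperimetric bubbles on $\R^n$ and $\mathbb S^n$}, Acta Math. 234 (2025).

\bibitem{Pon} A. C. Ponce, \emph{A new approach to Sobolev spaces and connections to $\Gamma$-convergence}, Calc. Var. Partial Differential Equations 19 (2004), 229--255.

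\bibitem{Rei} B. W. Reichardt, \emph{Proof of the double bubble conjecture in $\R^n$}, J. Geom. Anal. 18 (2008), 172--191.

\bibitem{RHLS} B. W. Reichardt, C. Heilmann, Y. Y. Lai, A. Spielman, \emph{Proof of the double bubble conjecture in $\R^4$ and certain higher dimensional cases}, Pacific J. Math. 208 (2003), 347--366.

\end{thebibliography}

\end{document}
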